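# Shift Operators and the Classification of Integrable Isotropic Spin Chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kennedy's conjecture that, for every spin, the Yang-Baxter integrable $\mathfrak{su}(2)$-invariant nearest-neighbor chains are exhausted by four families and one exceptional chain of spin 3. We show that the same list is complete for every simple Lie algebra and every multiple of a cominuscule weight, in particular for all rectangular Young diagrams of $\mathfrak{su}(n)$. For an arbitrary irreducible representation, we prove that an integrable Hermitian chain whose magnons all disperse comes from the Yangian of its full symmetry algebra. The main tool is a decomposition of the generators into shift operators, which turns the Yang-Baxter equation into a scalar functional equation.

## 1 Introduction, Overview and Outlook

Which rotation-invariant nearest-neighbor chains of spin $s$ are integrable? In 1992 Kennedy [1] searched numerically for $s\le 6$. He found four families and one extra solution at $s=3$, which led to the conjecture that there are no others. Batchelor and Yung [2] confirmed this by computer algebra for $s\le 27/2$. They also observed that every solution except the Temperley-Lieb one is a rational R-matrix of a Lie algebra containing $\mathfrak{su}(2)$. For general $s$, Bytsko [3] obtained restrictions on the first few eigenvalues of the R-matrix. Recent work [4], [5] shows that the same question decides which isotropic chains have local conserved charges, but the resulting classification in [4] still ends at $s=27/2$.

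In this article we settle the question for all $s$, and for a much larger class of chains. Let $V$ be a nontrivial irreducible representation, of dimension $d$, of a complex simple Lie algebra $\mathfrak g$. We call $V$ *rectangular* if its highest weight is a multiple of a cominuscule fundamental weight. For $\mathfrak{sl}(n)$ this means a rectangular Young diagram, so every spin qualifies. We prove that, up to a factor and an additive constant, the nontrivial integrable invariant Hamiltonian densities for rectangular $V$ are exactly

$$
\begin{aligned}
h_{\rm I}&=\mathbf P, &\qquad h_{\rm II}&=(d-2\epsilon)\,\mathbf P-2\epsilon d\,P_0,\\
h_{\rm III}&=\sum_{i=1}^r\psi\Big(\frac{\hat\ell_i+1}{2}\Big), & h_{\rm IV}&=P_0,\\
h_{\rm V}&=6\,\mathbf P+9\,P_3-14\,P_0 .
\end{aligned}\tag{1.1}
$$

Here $\mathbf P$ is the permutation, $\psi$ is the digamma function, and the $\hat\ell_i$ are the operator-valued shifted weights defined in Section 4.1. The densities $h_{\rm II}$ and $h_{\rm IV}$ occur when $V$ is self-dual, with $P_0$ the singlet projector and $\mathbf PP_0=\epsilon P_0$. The density $h_{\rm V}$ occurs only for spin 3, with $P_3$ the projector on total spin 3. These solutions are known. What is new is the completeness of the list.

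The method resembles that of Frassek, Łukowski, Meneghelli and Staudacher [6], whom we follow in Section 4.1. They split generators into pieces that shift the eigenvalues of a commuting family of operator-valued weights, and so reduce the Yang-Baxter equation (YBE) to scalar recurrences. There a Lax operator is given and the equation is linear in the unknown. Here nothing is given and the equation is cubic. In Section 2 we therefore take the commuting family from the unknown R-matrix itself. If the magnons over the ferromagnetic vacuum disperse, the scalar equation forces the R-matrix to be rational, and Yangian symmetry follows. For Hermitian chains this works for every $V$, and it explains the observation of [2]. Section 3 treats the remaining case of a flat magnon for rectangular $V$, where a positivity argument leaves only $h_{\rm IV}$. Section 4 assembles the list. Standard facts and one computation are placed in Appendices A and B.

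Several other ideas are borrowed. For $\mathfrak{sl}(2)$, the alternative between flat and dispersive chains and the study of the first nontrivial eigenvalue are in [3]. Maulik and Okounkov [7] use vacuum matrix elements, and recover a Lie algebra from the expansion at infinity, for R-matrices already known to be rational. Shifts of eigenvalues by elementary rational factors are familiar from $q$-characters [8]. The passage from a quasi-classical R-matrix to a Yangian representation is due to Drinfeld [9], and we include a proof in the form we need.

We do not classify chains that have a non-rectangular $V$ and a flat magnon. R-matrices that are not of difference form, and the $q$-deformed problem, are also left open.

## 2 Dispersive Chains

### 2.1 Review and Setup

We identify $\mathfrak g$ with its image in $\mathfrak{sl}(V)$, and give $V$ a scalar product invariant under the compact real form. Let $v$ be a unit highest weight vector, of weight $\lambda$. The invariant form is normalized so that long roots have $(\gamma,\gamma)=2$. For positive roots we choose $e_\gamma$ and $f_\gamma=e_\gamma^\dagger$ such that $[e_\gamma,f_\gamma]$ acts on a vector of weight $\nu$ by $(\nu,\gamma)$. We write $\rho$ for the Weyl vector and $\mathfrak l$ for the Levi subalgebra whose roots are those orthogonal to $\lambda$.

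Subscripts $1,2,3$ on operators denote sites, and $\langle y|_i$ is contraction with $y$ at site $i$. We use three elementary facts, proved in Appendix A.

- **(F1)** If $W$ is a $\mathfrak g$-module and $\zeta\neq0$ is a highest weight vector of $V\otimes W$, then $\langle v|_1\zeta\ne0$.
- **(F2)** The linear map $S\mapsto\langle v|_1S|v\rangle_1$ is injective on invariant operators on $V\otimes V$.
- **(F3)** Every Lie algebra between $\mathfrak g$ and $\mathfrak{sl}(V)$ is simple.

An invariant operator $h$ on $V\otimes V$ is called *integrable* if $h=\check R'(0)$, where $\check R(z)$ is analytic near zero, $\check R(0)=1$, and

$$
\check R_{12}(z_1)\check R_{23}(z_1+z_2)\check R_{12}(z_2)=\check R_{23}(z_2)\check R_{12}(z_1+z_2)\check R_{23}(z_1).\tag{2.1}
$$

We regard $h$ and $ah+b$, with $a\ne0$, as equivalent. For $R=\mathbf P\check R$ the YBE reads

$$
R_{12}(z_1-z_2)R_{13}(z_1)R_{23}(z_2)=R_{23}(z_2)R_{13}(z_1)R_{12}(z_1-z_2).\tag{2.2}
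$$

Write $\check R=\sum_n z^n\check R^{(n)}$. For $n\ge2$, the coefficient of $z_1^{n-1}z_2$ in (2.1) expresses $\check R^{(n)}_{12}-\check R^{(n)}_{23}$ through lower coefficients. Hence $h$ determines $\check R$ up to a scalar function. Conjugation by an on-site symmetry of $h$ therefore gives a proportional solution with the same trace, so $\check R$ shares all such symmetries. We may thus normalize

$$
\check R(z)\,v\otimes v=v\otimes v,\tag{2.3}
$$

which shifts $h$ by a constant. Putting $z_2=-z_1$ in (2.1) and using Schur's lemma gives

$$
\check R(z)\check R(-z)=1.\tag{2.4}
$$

If $h$ is Hermitian, then $\check R(\bar z)^\dagger$ is a normalized solution with the same $h$, so it equals $\check R(z)$. In that case $R(z)$ is unitary for imaginary $z$.

### 2.2 The One-Magnon Block

Let $\alpha$ be a simple root with $(\lambda,\alpha)>0$, and put $v_\alpha=f_\alpha v$. The weight space $2\lambda-\alpha$ is spanned by $v\otimes v_\alpha$ and $v_\alpha\otimes v$. Their sum is fixed by $\check R$, and their difference is the only highest weight vector of this weight. On this space we therefore have $\check R=1+\varphi(z)\pi$ with $\pi=\mathbf P-1$.

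On the three-dimensional weight space $3\lambda-\alpha$ one has $\pi_{12}^2=-2\pi_{12}$ and $\pi_{12}\pi_{23}\pi_{12}=\pi_{12}$, and likewise with $12$ and $23$ exchanged. So (2.1) becomes

$$
\varphi(z_1+z_2)\big(1-\varphi(z_1)\varphi(z_2)\big)=\varphi(z_1)+\varphi(z_2)-2\varphi(z_1)\varphi(z_2).
$$

Differentiating at $z_2=0$ gives $\varphi'=c_\alpha(1-\varphi)^2$, where $c_\alpha=\varphi'(0)$. On the one-magnon block we conclude that

$$
R(z)=\frac{c_\alpha z+\mathbf P}{c_\alpha z+1}.\tag{2.5}
$$

A magnon $v_\alpha$ with momentum $p$ has energy $2c_\alpha(\cos p-1)$. We call it *flat* if $c_\alpha=0$. We call $h$ *dispersive* if no magnon is flat, and we assume this for the rest of Section 2.

### 2.3 Shift Operators and Rationality

Consider the operators on $V$ given by

$$
A(z)=\langle v|_1R(z)|v\rangle_1,\qquad B(z)=\langle v|_1R(z)|v_\alpha\rangle_1 .
$$

We abbreviate $f=f_\alpha$ and $c=c_\alpha$. Invariance of $R$ gives $B(z)=[f,A(z)]$, and shows that $A(z)$ commutes with $\mathfrak l$.

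Take matrix elements of (2.2) at sites 1 and 2, with bra $v\otimes v$. The ket $v\otimes v$ gives $[A(z_1),A(z_2)]=0$. By (2.5), the ket $v\otimes v_\alpha$ gives

$$
c\,(z_1-z_2)\,[A(z_1),B(z_2)]=A(z_2)B(z_1)-A(z_1)B(z_2).
$$

Eliminating $B$, we obtain

$$
c\,(z_1-z_2)\,\big[A(z_1),[f,A(z_2)]\big]=A(z_2)fA(z_1)-A(z_1)fA(z_2).\tag{2.6}
$$

The family $A(z)$ now takes the place of the shifted weights of [6]. Decompose $V=\bigoplus_aV_a$ into joint generalized eigenspaces, labelled by analytic functions $a(z)$. Split $f$ into shift operators $f^{\tilde aa}:V_a\to V_{\tilde a}$.

Each shift operator satisfies (2.6) separately. On $\mathrm{Hom}(V_a,V_{\tilde a})$, left and right multiplication by $A(z)$ commute, and their only eigenvalues are $\tilde a(z)$ and $a(z)$. So if $f^{\tilde aa}\neq0$, then (2.6) holds with these multiplications replaced by their eigenvalues. When $a\not\equiv0$, the result can be written in terms of $b=1-\tilde a/a$ as

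$$
b(z_2)-b(z_1)=c\,(z_1-z_2)\,b(z_1)b(z_2).
$$

Either $b=0$, or $1/b(z)-cz$ is constant. Thus

$$
\tilde a(z)=a(z)\qquad\text{or}\qquad\tilde a(z)=a(z)\,\frac{z-z_0-1/c}{z-z_0}\quad\text{for some }z_0\in\mathbb C.\tag{2.7}
$$

The simple root vectors with $(\lambda,\alpha)=0$ lie in $\mathfrak l$ and preserve each $V_a$. Moreover $A(z)v=v$, and $V$ is generated from $v$ by the $f_\alpha$. Hence every eigenvalue $a(z)$ is a finite product of the factors in (2.7). It is rational, with $a(\infty)=1$.

We next pass from the eigenvalues to the operator. Suppose first that $V$ is multiplicity-free under $\mathfrak l$. This holds for $\mathfrak{sl}(2)$ and, as we recall in Section 3.1, for every rectangular $V$. Then $A(z)$ is a scalar on each $\mathfrak l$-component, so it is rational and $A(\infty)=1$.

Now let $V$ be arbitrary and $h$ Hermitian. For small $z\ne0$ the operator $A(z)$ is invertible. Define commuting linear maps on $\mathrm{End}\,V$ by $W_z(X)=A(z)^{-1}XA(z)-X$. Multiplying (2.6) from the left by $A(z_1)^{-1}A(z_2)^{-1}$ gives

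$$
\big(1+c\,(z_1-z_2)W_{z_2}\big)W_{z_1}f=W_{z_2}f .
$$

For fixed $z_2$, the operator in brackets has an inverse that is rational in $z_1$. So $A(z)^{-1}f_\alpha A(z)$ is rational for every simple root $\alpha$. Applying products of these operators to $v$ shows that $A(z)^{-1}$ is rational.

By (F2), $R(z)$ is rational. It is unitary on the imaginary axis, so $R(\infty)$ exists and is unitary. Then $A(\infty)$ is a contraction of trace $d$, and therefore equals $1$.

In both cases (F2) yields

$$
R(z)\ \text{is rational},\qquad R(\infty)=1.\tag{2.8}
$$

### 2.4 Yangian Symmetry from the Expansion at Infinity

The full symmetry algebra of the chain is

$$
\mathfrak g'=\{x\in\mathfrak{sl}(V):[x_1+x_2,h]=0\}.
$$

It is simple by (F3), and $R$ is $\mathfrak g'$-invariant. Let $\Omega=\sum_aI_a\otimes I_a$, where $I_a$ is an orthonormal basis of $\mathfrak g'$. By (2.8) we may expand

$$
R(z)=1+\frac{\mathbf r}{z}+\frac{\frac12\mathbf r^2+\mathbf t}{z^2}+\cdots .
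$$

In (2.2), let $z_2\to\infty$ at fixed $z=z_1-z_2$. The first order gives $[R_{12}(z),\mathbf r_{13}+\mathbf r_{23}]=0$. Applying linear functionals at site 3, we see that the first tensor factor of $\mathbf r$ lies in $\mathfrak g'\oplus\mathbb C$. The limit $z_1\to\infty$ at fixed $z_2$ shows the same for the second factor.

By invariance, $\mathbf r$ is a combination of $\Omega$ and $1$. It is not a scalar, by (2.5). After rescaling $z$ we may assume $\mathbf r=\Omega+\text{const}$.

At second order the term $\frac12(\mathbf r_{13}+\mathbf r_{23})^2$ commutes with $R_{12}$ and drops out. What remains is

$$
R_{12}(z)\Big(\mathbf t_{13}+\mathbf t_{23}-z\Omega_{13}+\tfrac12[\Omega_{13},\Omega_{23}]\Big)=\Big(\mathbf t_{13}+\mathbf t_{23}-z\Omega_{13}-\tfrac12[\Omega_{13},\Omega_{23}]\Big)R_{12}(z).
$$

For $x\in\mathfrak g'$, let $\tau_x$ be the multiple of $Y\mapsto\mathrm{tr}(xY)$ that restricts to $(x,\cdot)$ on $\mathfrak g'$. Define the equivariant map $J:\mathfrak g'\to\mathrm{End}\,V$ by $J(x)=-(1\otimes\tau_x)\mathbf t$. Applying $-\tau_x$ at site 3 gives

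$$
R(z)\,J^+(x)=J^-(x)\,R(z),\qquad J^\pm(x)=zx_1+J(x)_1+J(x)_2\pm\tfrac12[x_1,\Omega].\tag{2.9}
$$

This is the intertwining relation of the Yangian $Y(\mathfrak g')$. In Appendix B we check that $J$ obeys the Yangian's defining relations.

For generic $z$, the operators $x_1+x_2$ and $J^+(x)/z$ generate $\mathrm{End}(V\otimes V)$, because they do so at $z=\infty$. Hence (2.9) determines the invariant operator $R$ up to a scalar function. We have proved the following.

**Theorem 1.** *Let $h$ be integrable and dispersive. Assume that $h$ is Hermitian, or that $V$ is multiplicity-free under $\mathfrak l$. Then the normalized R-matrix is rational, and $V$ extends to a representation of $Y(\mathfrak g')$, where $\mathfrak g'$ is the full symmetry algebra of $h$. After a rescaling of $z$, the R-matrix is the $\mathfrak g'$-invariant solution of (2.9), which is unique up to a scalar function.*

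## 3 Flat Chains

### 3.1 Stating the Problem

From now on $V$ is rectangular and $h$ need not be Hermitian. Thus $\lambda=k\omega$, where $\omega$ is the fundamental weight of a simple root $\alpha$ that has coefficient one in the highest root. In Bourbaki's labelling, $\omega$ is any fundamental weight of $A_n$, or $\omega_1$ of $B_n$, $\omega_n$ of $C_n$, one of $\omega_1,\omega_{n-1},\omega_n$ of $D_n$, one of $\omega_1,\omega_6$ of $E_6$, or $\omega_7$ of $E_7$. There is a single magnon, so the only case not covered by Section 2 is $c_\alpha=0$.

The root $\alpha$ is long, and $(\omega,\cdot)$ defines a grading $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak l\oplus\mathfrak g_1$. The subspaces $\mathfrak g_{\pm1}$ are abelian and irreducible under $\mathfrak l$. We say that a vector of weight $\nu$ in $V^{\otimes n}$ has *degree* $(\omega,n\lambda-\nu)$, and we indicate degrees by superscripts. For example, $V^{(0)}=\mathbb Cv$ and $V^{(1)}=\mathfrak g_{-1}v$. For $\mathfrak{sl}(2)$, the degree is the number of lowering operators applied to the vacuum.

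We use two classical results on polynomial functions on $\mathfrak g_1$.

- **(S1)** There are long roots $\gamma_1=\alpha,\gamma_2,\dots,\gamma_r$ of $\mathfrak g_1$ which are mutually orthogonal, and whose differences are not roots, with the following property. The polynomials form a multiplicity-free sum of irreducible $\mathfrak l$-modules $\mathcal P_{\mathbf n}$ with highest weights $-\sum n_i\gamma_i$, where $n_1\ge\dots\ge n_r\ge0$ are integers [10].
- **(S2)** If $\mathbf n\ne0$ and $\mathcal P_{\mathbf n}$ is one-dimensional, then $\mathfrak g_1$ is of tube type, $\mathbf n=(t,\dots,t)$, and $\mathcal P_{\mathbf n}$ is spanned by the power $\Delta^t$ of the Jordan determinant. The derivatives of $\Delta^t$ of all orders span the sum of the $\mathcal P_{\mathbf n'}$ with $n_1'\le t$. See [10] and the binomial expansion of $\Delta^t$ in [11].

The map $y\mapsto\langle v|e^X|y\rangle$, with $X\in\mathfrak g_1$, embeds $V$ in these polynomials. It preserves degrees, is $\mathfrak l$-equivariant up to the character $\lambda$, and turns the action of $\mathfrak g_1$ into differentiation. So $V$ is multiplicity-free under $\mathfrak l$, with highest weights of the form $\lambda-\sum n_i\gamma_i$.

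By (F1), the contraction $\langle v|_1$ embeds the highest weight vectors of $V\otimes W$ in the $\mathfrak l$-highest weight vectors of $W$. Hence $V\otimes V$ and $\mathrm{End}\,V$ are multiplicity-free. The components of $V\otimes V$ have highest weights

$$
\mu=2\lambda-\sum_in_i\gamma_i .\tag{3.1}
$$

They are mutually orthogonal, and $\mathbf P$ and $\check R(z)$ are scalars on each.

Assume now that $c_\alpha=0$ and that $F(z)=\check R(z)-1$ is not identically zero. Let $\tilde M$ be the sum of the components on which $F\not\equiv0$, and let $m$ be the lowest degree occurring in $\tilde M$. By (2.3) and (2.5), $m\ge2$. Among the highest weight vectors of degree $m$ in $\tilde M$, choose a unit vector $u$ whose weight $\mu$ is maximal in the dominance order. Our task is to show that $\mu=0$.

### 3.2 The Yang-Baxter Equation in Low Degrees

Let $\zeta$ be a highest weight vector of $(\tilde M\otimes V)\cap(V\otimes\tilde M)$. By (F1), $\langle v|_2\zeta\ne0$. This vector has degree at least $m$ at site 1, and also at site 3. Therefore $\tilde M\otimes V$ and $V\otimes\tilde M$ intersect trivially in degrees below $2m$. All three-site identities in the rest of Section 3 are understood in these degrees.

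Insert $\check R=1+F$ into (2.1). Each nonconstant term has its range in one of these two subspaces, according to its leftmost factor. It vanishes on the orthogonal complement of one of them, according to its rightmost factor. Since the subspaces are independent, the four kinds of terms cancel separately. Two of the resulting equations are

$$
F_{12}(z_1)F_{23}(z_1+z_2)=F_{12}(z_1+z_2)F_{23}(z_1),\tag{3.2}
$$

$$
F_{12}(z_1)F_{23}(z_1+z_2)F_{12}(z_2)=F_{12}(z_1+z_2)-F_{12}(z_1)-F_{12}(z_2)-F_{12}(z_1)F_{12}(z_2).\tag{3.3}
$$

Let $\chi(z)$ be the eigenvalue of $F$ on $u$. Let $M$ be the sum of all components with this eigenvalue, and $p$ the orthogonal projector on $M$.

Suppose $\tilde\chi\not\equiv0$ is an eigenvalue whose projector $\tilde p$ satisfies $p_{12}\tilde p_{23}\ne0$. Then (3.2) gives $\tilde\chi=\kappa\chi$ for a constant $\kappa$. By (2.4), both functions solve $\chi(z)+\chi(-z)+\chi(z)\chi(-z)=0$, which forces $\kappa=1$. Thus $p_{12}F_{23}=\chi\,p_{12}p_{23}$, and (3.3) shows that $p_{12}p_{23}p_{12}$ is a constant multiple of $p_{12}$. Since $p$ commutes with $\mathbf P$, we also have

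$$
p_{12}p_{23}p_{12}=(p_{12}\mathbf P_{13}p_{12})^2 .
$$

For $n\in M$ and $y\in V$, direct evaluation gives

$$
\langle n\otimes y|\mathbf P_{13}|n\otimes y\rangle=\big\|\langle y|_1n\big\|^2\ge0 .\tag{3.4}
$$

The degree $m$ part of $M\otimes V$ is $M^{(m)}\otimes v$. By (3.4) and (F1), the operator $p_{12}\mathbf P_{13}p_{12}$ is positive semidefinite and nonzero there. So the constant is $q^2$ for some $q>0$. On $M\otimes V$ we obtain a Hermitian operator $\Sigma$ that commutes with $\mathfrak g$ and satisfies

$$
\Sigma=q^{-1}p_{12}\mathbf P_{13}p_{12},\qquad\Sigma^2=1,\qquad\Sigma=1\ \text{ on }M^{(m)}\otimes v .\tag{3.5}
$$

### 3.3 The Reduced Density Matrix

Define an antilinear map on $V$ by $\theta y=\langle y|_1u$. It sends degree $j$ to degree $m-j$. Since $\mathbf Pu=\pm u$, the reduced density matrix of $u$ is $\Theta=\pm\theta^2$, and $\langle y|\Theta|y\rangle=\|\theta y\|^2$. Let $U$ be the common range of $\theta$ and $\Theta$. Because $u$ is a highest weight vector,

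$$
\theta f_\gamma=-e_\gamma\theta .\tag{3.6}
$$

Put $w=\theta v$. By (3.6), $U=\mathbb Cw\oplus U'$, where $U'$ has degrees below $m$ and is generated from $e_\alpha w$ by the raising operators. Here $e_\alpha w\ne0$, for otherwise $w$ would be a highest weight vector of $V$ of positive degree.

For an orthonormal basis $y_j$ of $V$ we have

$$
q\,\Sigma(u\otimes y)=\sum_jp(y\otimes\theta y_j)\otimes y_j ,\tag{3.7}
$$

and the component of this vector in $u\otimes V$ is $u\otimes\Theta y$. In particular, (3.5) gives $\Theta v=qv$, and hence $\Theta w=qw$.

Consider next $\xi=u\otimes v_\alpha$, which has degree $m+1<2m$. The degree $m+1$ part of $M\otimes V$ is

$$
\big(M^{(m)}\otimes V^{(1)}\big)\oplus\big(M^{(m+1)}\otimes v\big).
$$

By maximality of $\mu$, the vector $\xi$ spans its weight space in the first summand. So $\Sigma\xi=\tau\xi+\eta$ with $\eta\in M\otimes v$. We have $\tau>0$, because $\theta v_\alpha=-e_\alpha w\neq0$. From $\Sigma^2=1$ we get $\Sigma\eta=(1-\tau^2)\xi-\tau\eta$, so

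$$
\langle\eta|\Sigma|\eta\rangle=-\tau\|\eta\|^2 .
$$

The left side is nonnegative by (3.4). Hence $\eta=0$, and

$$
\Sigma(u\otimes v_\alpha)=u\otimes v_\alpha .\tag{3.8}
$$

It follows that $\Theta=q$ on $v_\alpha$, and therefore also on $y=e_\alpha w$. The vector $u\otimes y$ has degree $2m-1$, and the involution $\Sigma$ has expectation value $1$ in it. So it is fixed by $\Sigma$, and (3.7) gives

$$
p(y\otimes U)\subset\mathbb Cu .\tag{3.9}
$$

The set of all $y$ with property (3.9) is stable under raising operators. Indeed, $U$ is stable under them, $e_\gamma u=0$, and

$$
p(e_\gamma y\otimes y')=e_\gamma\,p(y\otimes y')-p(y\otimes e_\gamma y').
$$

Thus (3.9) holds for every $y\in U'$, and (3.7) reduces to $q\Sigma(u\otimes y)=u\otimes\Theta y$. These vectors have degree below $2m$, so $\Theta^2=q^2$ on $U'$. Since $\Theta$ is positive semidefinite, we conclude that

$$
\Theta/q\ \text{ is the orthogonal projector on }U .\tag{3.10}
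$$

### 3.4 Determining the Highest Weight

We first show that $\mu$ is a multiple of $\omega$. For $\mathfrak{sl}(2)$ there is nothing to prove.

Suppose that $(\mu,\beta)>0$ for a simple root $\beta\neq\alpha$. Let $\sigma$ be the sum of the simple roots on the path from $\alpha$ to $\beta$ in the Dynkin diagram. It is a root of $\mathfrak g_1$, and $(\mu,\sigma)>(\mu,\alpha)$. The weight spaces of $V^{(1)}$ are one-dimensional and $\|f_\sigma v\|^2=k$. So (3.4) and (3.10) give

$$
E:=\langle u\otimes f_\sigma v|\Sigma|u\otimes f_\sigma v\rangle\in\{0,k\}.\tag{3.11}
$$

We now compute $E$ in a second way. Let $N$ be the $\mathfrak l$-module generated by $u$, and take the $f_\gamma$ as an orthonormal basis of $\mathfrak g_{-1}$. Define two maps from $N\otimes\mathfrak g_{-1}$ to $M\otimes V$ by

$$
\mathsf i(n\otimes f)=n\otimes fv,\qquad\mathsf j(n\otimes f)=fn\otimes v .
$$

Both are $\mathfrak l$-equivariant up to the character $\lambda$. Their ranges are orthogonal, and $\mathsf i/\sqrt k$ is an isometry. By (3.5), $\Sigma$ fixes the range of $\mathsf i+\mathsf j$.

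Write $u\otimes f_\sigma=\xi_0+\xi_1$, where $\xi_0$ is the projection on the $\mathfrak l$-module generated by $u\otimes f_\alpha$. Lowering $u\otimes f_\alpha$ along the path produces a nonzero coefficient of $u\otimes f_\sigma$, so $\xi_0\ne0$. By (3.8), $\Sigma$ fixes $\mathsf i\xi_0$.

The vector $\xi_1$ lies in components with highest weights $\mu-\sigma'$, where $\sigma'\ne\alpha$ is the sum over an initial segment of the path. Since $\sigma'-\alpha$ is a root, $\sigma'$ is none of the $\gamma_i$. The $\gamma_i$ are long and orthogonal, so $\sigma'$ is not in their integer span either. By (3.1) and (S1), $V$ then has no $\mathfrak l$-component of highest weight $\mu-\lambda-\sigma'$. Therefore $\langle v|_1\mathsf j\xi_1=0$, and (3.4) gives $\langle\mathsf j\xi_1|\Sigma|\mathsf j\xi_1\rangle=0$.

Pair the identity $\Sigma(\mathsf i\xi_1+\mathsf j\xi_1)=\mathsf i\xi_1+\mathsf j\xi_1$ with $\mathsf j\xi_1$ and then with $\mathsf i\xi_1$. This gives

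$$
\langle\mathsf j\xi_1|\Sigma|\mathsf i\xi_1\rangle=\|\mathsf j\xi_1\|^2,\qquad\langle\mathsf i\xi_1|\Sigma|\mathsf i\xi_1\rangle=\|\mathsf i\xi_1\|^2-\|\mathsf j\xi_1\|^2 .
$$

The first equation implies $\|\mathsf j\xi_1\|^2\le\|\mathsf i\xi_1\|^2<k$. The second implies $E=k-\|\mathsf j\xi_1\|^2$. Finally, Schur's lemma and $\|f_\gamma u\|^2=(\mu,\gamma)$ give

$$
\|\mathsf j\xi_1\|^2=(\mu,\sigma)-(\mu,\alpha)\|\xi_0\|^2>0 .
$$

Thus $0<E<k$, which contradicts (3.11). So $\mu$ is a multiple of $\omega$.

It follows that $u$ and $w$ span one-dimensional $\mathfrak l$-modules, and that $U$ is an $\mathfrak l$-module. As $U$ contains $v_\alpha$, it contains $V^{(1)}$.

Let $y\in U$ be a unit vector of weight $\nu$ such that $\mathfrak g_{-1}y\subset U$. Then $\bar y=\theta y/\sqrt q$ is a unit vector of weight $\mu-\nu$. By (3.6) and (3.10), $\|e_\gamma\bar y\|=\|f_\gamma y\|$ for every positive root $\gamma$. Evaluating the quadratic Casimir on $y$ and on $\bar y$ gives

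$$
(\nu,\nu-2\rho)+2\sum_{\gamma>0}\|f_\gamma y\|^2=(\mu-\nu,\mu-\nu+2\rho)+2\sum_{\gamma>0}\|e_\gamma\bar y\|^2 ,
$$

that is,

$$
(\mu,\ \mu-2\nu+2\rho)=0 .\tag{3.12}
$$

Assume $\mu\ne0$. For $y=v$, equation (3.12) says that

$$
m=(\omega,2\lambda-\mu)=(\omega,2\rho)=\dim\mathfrak g_1 .
$$

For $\mathfrak{sl}(2)$ this already contradicts $m\ge2$. In higher rank we have $\dim\mathfrak g_1>r$, because the sum of $\alpha$ and an adjacent simple root is not among the $\gamma_i$. By (S2), $w$ corresponds to $\Delta^t$ with $tr=m$, so $t\ge2$. The derivatives of $\Delta^t$ then include all quadratic polynomials, so $V^{(2)}\subset U$. Hence (3.12) also holds for $\nu=\lambda-\alpha$. Subtracting the two equations gives $(\mu,\alpha)=0$, which is impossible for a nonzero multiple of $\omega$.

Therefore $\mu=0$ and $u$ is a singlet. Every other component of $V\otimes V$ begins in a lower degree than the singlet, so $\tilde M=\mathbb Cu$. This proves the following.

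**Theorem 2.** *Let $V$ be rectangular, and let $h$ be integrable and not a multiple of the identity. If the magnon is flat, then $V$ is self-dual and $h$ is equivalent to $P_0$.*

## 4 Hamiltonians

### 4.1 The Intertwining Relation, Revisited

We return to dispersive $h$, with $V$ rectangular. Since $\mathrm{End}\,V$ is multiplicity-free under $\mathfrak g$, it is so under $\mathfrak g'$. Hence $J(x)$ is a constant multiple of $x$, and it drops out of (2.9). With $D=\frac12(x_1-x_2)$, that equation becomes

$$
\check R(z)\big(\tfrac12[D,\Omega]+zD\big)=\big(\tfrac12[D,\Omega]-zD\big)\check R(z),\qquad x\in\mathfrak g'.\tag{4.1}
$$

In particular, the symmetry algebra $\mathfrak g'$ determines $h$ up to equivalence.

For $\mathfrak g'=\mathfrak g$ we solve (4.1) as in [6]. The answer agrees with the tensor product graph formula [12]. Let $\hat\ell_i$ act on the component of highest weight $\mu$ by the shifted weight $\ell_i=(\mu+\rho,\gamma_i)$.

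The operators $D$ transform in the adjoint representation, so they change $\mu$ by a root or by zero. Zero is excluded because $D$ anticommutes with $\mathbf P$. By (3.1), the only possible roots are $\pm\gamma_i$. The shift $\mu\to\mu-\gamma_i$ lowers $\ell_i$ by 2, fixes the other $\ell_j$, and lowers $\Omega$ by $\ell_i-1$. So (4.1) holds if the eigenvalues of $\check R$ satisfy

$$
\check R_{\mu-\gamma_i}(z)\Big(\frac{\ell_i-1}{2}+z\Big)=\Big(\frac{\ell_i-1}{2}-z\Big)\check R_\mu(z).
$$

Up to a scalar function, the solution is

$$
\check R(z)=\prod_{i=1}^r\frac{\Gamma\big(\frac{\hat\ell_i+1}{2}+z\big)}{\Gamma\big(\frac{\hat\ell_i+1}{2}-z\big)},\qquad\check R(0)=1,\qquad\check R'(0)=2h_{\rm III}.\tag{4.2}
$$

The usual argument shows that (4.2) solves the YBE. Both sides of (2.1) commute with $\mathfrak g$. By (4.1), both intertwine the operators

$$
\sum_{i=1}^3\zeta_ix_i+\tfrac12\sum_{i<j}[x_i,\Omega_{ij}],\qquad(\zeta_1,\zeta_2,\zeta_3)=(z_1+z_2,\,z_1,\,0),
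$$

with the same operators for the reversed order of the $\zeta_i$. For generic $z_1,z_2$, these operators and $\mathfrak g$ generate $\mathrm{End}(V^{\otimes3})$, as one sees by scaling $z_1,z_2$ to infinity. So the two sides are proportional, and they agree on $v\otimes v\otimes v$.

### 4.2 The Complete List

Dynkin determined all pairs of simple Lie algebras $\mathfrak g\subset\mathfrak g'$ that act irreducibly on the same space [13, Table 5]. When $V$ is rectangular for $\mathfrak g$, his classification leaves only these possibilities for $\mathfrak g'$:

- $\mathfrak g$ itself;
- $\mathfrak{sl}(V)$;
- for self-dual $V$, the algebra $\mathfrak{so}(V)$ or $\mathfrak{sp}(V)$ of the invariant bilinear form;
- $G_2$, when $\mathfrak g=\mathfrak{sl}(2)$ and $d=7$.

The first case gives $h_{\rm III}$. The densities $h_{\rm I}$, $h_{\rm II}$ and $h_{\rm V}$ come from the known rational R-matrices of the other three cases [1], [2], [14]. They are dispersive and have exactly these symmetry algebras, so by Section 4.1 they are the only such densities. The Temperley-Lieb density $h_{\rm IV}$ is also known to be integrable [1], [2]. Combining this with Theorem 2, we obtain the classification.

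**Theorem 3.** *Let $V$ be a rectangular representation of a simple Lie algebra. Let $h$ be an invariant operator on $V\otimes V$, not necessarily Hermitian, and not a multiple of the identity. Then $h$ is integrable if and only if it is equivalent to one of the densities (1.1).*

### 4.3 Isotropic Chains and Their Conserved Charges

For $\mathfrak{sl}(2)$ and spin $s$ we have $d=2s+1$, $\epsilon=(-1)^{2s}$ and $h_{\rm III}=\psi(\mathbb J+1)$, where $\mathbb J$ is the total spin of the two sites. In this case (4.2) is the R-matrix of Kulish, Reshetikhin and Sklyanin [15], and Theorem 3 is Kennedy's conjecture. There is one nontrivial integrable chain for $s=\frac12$. There are three for $s=1$, five for $s=3$, and four for every other spin.

Two recent theorems turn this into a statement that does not mention R-matrices. Both concern the Reshetikhin condition

$$
\big[h_{12}+h_{23},[h_{12},h_{23}]\big]=X_{23}-X_{12}\quad\text{for some two-site operator }X .\tag{4.3}
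$$

Sanatani, Shiraishi and Ishii [5] prove that a Hermitian $h$ satisfies (4.3) if and only if it is integrable in the sense of Section 2.1. So for rectangular $V$, the list (1.1) contains all nontrivial invariant Hermitian solutions of (4.3).

Shiraishi and Yamaguchi [4] prove that an isotropic spin-$s$ chain of length $L$ which violates (4.3) has no local conserved charge of range between $3$ and $L/2-1$. By Theorem 3, this conclusion holds, for every $s$, for all nontrivial Hermitian isotropic nearest-neighbor chains outside the list (1.1).

## Appendix A. Review of Three Facts from Representation Theory

**(F1)** Since $\zeta$ is killed by raising operators, $\langle f_\gamma y|_1\zeta=-e_\gamma\langle y|_1\zeta$. If $\langle v|_1\zeta=0$, then $\langle y|_1\zeta=0$ for all $y$, so $\zeta=0$.

**(F2)** The element $|v\rangle\langle v|$ of $V\otimes V^*$ is the product of a highest and a lowest weight vector, so it generates this module. For invariant $S$, the operators $X$ with $\mathrm{tr}_1(X_1S)=0$ form a submodule. If it contains $|v\rangle\langle v|$, it is all of $\mathrm{End}\,V$, and $S=0$.

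**(F3)** An irreducible subalgebra of $\mathfrak{sl}(V)$ is semisimple. If it were not simple, $V$ would be a tensor product of two nontrivial irreducible $\mathfrak g$-modules, with highest weights $\lambda'$ and $\lambda''$. By Schur's lemma, the split Casimir of $\mathfrak g$ on this product would be a scalar. But it is traceless, and it equals $(\lambda',\lambda'')>0$ on the highest weight vector.

## Appendix B. Derivation of the Yangian Relations

For $\mathfrak g'=\mathfrak{sl}(2)$, equivariance makes $J(x)$ a multiple of $x$, which defines an evaluation representation. Assume from now on that $\mathfrak g'\ne\mathfrak{sl}(2)$.

Let $\mathcal K$ be the kernel of the bracket $\Lambda^2\mathfrak g'\to\mathfrak g'$. We write an element of $\mathcal K$ as $x\wedge y$, with a finite sum understood. Let $\hat\Phi\in U(\mathfrak g')$ be the symmetrization of the cubic polynomial

$$
\Phi(\xi)=\big(\xi,[[\xi,x],[\xi,y]]\big)=\big(x,(\mathrm{ad}\,\xi)^3y\big).
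$$

In Drinfeld's presentation [9], [16, Section 12.1], an equivariant linear map $J$ defines a representation of $Y(\mathfrak g')$ exactly when

$$
Z:=[J(x),J(y)]-\tfrac1{12}\hat\Phi
$$

vanishes for all $x\wedge y\in\mathcal K$.

Put $K(x)=[x_1,\Omega]=\sum_a[x,I_a]\otimes I_a$. The identity

$$
[a\otimes b,a'\otimes b']=\tfrac12[a,a']\otimes\{b,b'\}+\tfrac12\{a,a'\}\otimes[b,b']
$$

shows that $[K(x),K(y)]$ is the symmetrization of

$$
\big(\xi,[[\eta,x],[\eta,y]]\big)+\big(\eta,[[\xi,x],[\xi,y]]\big)=\tfrac13\big(\Phi(\xi+\eta)-\Phi(\xi)-\Phi(\eta)\big).
$$

Here $\xi$ and $\eta$ refer to sites 1 and 2. The equality follows by expanding $(\mathrm{ad}\,\xi+\mathrm{ad}\,\eta)^3$ and using $(\mathrm{ad}\,\xi)^2[x,y]=(\mathrm{ad}\,\eta)^2[x,y]=0$. Symmetrization respects the coproduct, so

$$
[K(x),K(y)]=\tfrac13\big(\hat\Phi_{12}-\hat\Phi_1-\hat\Phi_2\big),
$$

where $\hat\Phi_{12}$ is the action of $\hat\Phi$ on $V\otimes V$.

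By equivariance and the Jacobi identity, the terms of $[J^\pm(x),J^\pm(y)]$ that contain $z$, or that mix $J$ with $K$, are linear in $[x,y]$. They therefore vanish. For example,

$$
[J(x)_1,K(y)]-[J(y)_1,K(x)]=\sum_aJ\big([[x,y],I_a]\big)\otimes I_a=0 .
$$

We are left with

$$
[J^\pm(x),J^\pm(y)]=Z_1+Z_2+\tfrac1{12}\hat\Phi_{12}.
$$

The right side does not depend on the sign, and $\hat\Phi_{12}$ commutes with $R$. By (2.9), $Z_1+Z_2$ commutes with $R$, so $Z\in\mathfrak g'\oplus\mathbb C$.

By the Jacobi identity, the action of $\Omega$ on $\Lambda^2\mathfrak g'$ factors through the bracket. Hence the Casimir on $\mathcal K$ is twice that of the adjoint representation, and $\mathcal K$ contains neither the adjoint nor the trivial representation. The equivariant map $Z:\mathcal K\to\mathfrak g'\oplus\mathbb C$ is therefore zero.
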